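\documentclass[pre,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}

\DeclareMathOperator{\prob}{Prob}
\DeclareMathOperator{\var}{Var}
\newcommand{\Ot}{\widetilde O}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{Velocity and diffusion constant of a noisy traveling wave beyond the
soluble case: directed polymers with exponential or Gaussian disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The infinite range directed polymer with $N$ transverse sites is a noisy
traveling wave which Brunet and Derrida solved for Gumbel disorder. We obtain
rigorously its velocity $v_N$, its diffusion constant $D_N$ and the generating
function of its position, for large $L=\ln N$, in cases which are not soluble.
The Gumbel expansions hold unchanged for a whole class of distributions with an
exponential tail. For Gaussian disorder we find $D_N\sim\pi^4/(3L^3)$ and
$v_N=\sqrt{2L}\,[1-\pi^2/(2L_{\rm eff}^2)+o(L^{-3})]$, where
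$L_{\rm eff}=L-2\zeta(\frac12)\sqrt{L/\pi}+2\ln L-\ln(2\pi^2)+1-\gamma_E$.
This establishes, in a microscopic model and with the long time limit taken
first, the $\ln^{-3}N$ law predicted for the diffusion of pulled fronts.
\end{abstract}

\maketitle

A front which invades an unstable state, as in the
Fisher-Kolmogorov-Petrovsky-Piscounov (F-KPP) equation
$\partial_tu=\partial_x^2u+u-u^2$, is pulled by its leading edge. It is
therefore very sensitive to the noise produced by a finite number $N$ of
particles. Let $v(\gamma)$ be the velocity of the wave which decays like
$e^{-\gamma x}$, let $\gamma_0$ be the point where $v$ is minimal, and set
$L=\ln N$. The cutoff argument \cite{BD97} and the phenomenological theory of
\cite{BDMM} predict for the velocity and the diffusion constant
\begin{equation}
v_N\simeq v(\gamma_0)-\frac{\pi^2\gamma_0^2v''(\gamma_0)}{2(L+3\ln L)^2},
\qquad D_N\simeq\frac{\pi^4\gamma_0v''(\gamma_0)}{3L^3}.
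\label{pheno}
\end{equation}
The leading $L^{-2}$ shift has been proved for the noisy F-KPP equation
\cite{MMQ} and for branching processes with selection \cite{BG,DS}. For
branching Brownian motion with selection, Maillard \cite{Maillard} obtained the
full statistics of the position on times of order $L^3$, from a specially
prepared initial condition. This does not determine $v_N$ or $D_N$, for which
$t\to\infty$ at fixed $N$, and we know of no proof of the $L^{-3}$ law in that
limit.

Brunet and Derrida \cite{BD04} computed $v_N$ and $D_N$ for one noisy front, the
infinite range directed polymer with Gumbel bond energies. In that case
$D_N\sim\pi^2/(3L)$, so (\ref{pheno}) cannot be tested, and they raised the
problem of other distributions. Comets, Quastel and Ram\'\i rez \cite{CQR} showed
that the shape of the front is stable under perturbations of the Gumbel law.
They found a Cauchy scaling limit for the position in the Gumbel case and left
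the scaling limit open for every other law. The velocity is also known for
several distributions bounded from above \cite{CQR,Cortines,CC}, and a soluble
version exists at positive temperature \cite{CMR}. As far as we know, the large
$N$ behavior of $D_N$ has been found only in the soluble cases.

Here we treat two kinds of disorder for which there is no exact solution. For
exponential tails we show that the expansions of \cite{BD04} are universal. For
Gaussian disorder we prove the $L^{-2}$ shift and the $L^{-3}$ law with the
amplitudes of (\ref{pheno}), and we compute the effective width of the front up
to $o(1)$. We borrow the Laplace transform calculation from \cite{BD04}. The
idea of weighting the particles by an eigenfunction on an interval slightly
longer than $L$ comes from \cite{BDMM,BBS,Maillard}.

The model consists of $N$ points on the line, which evolve by
\begin{equation}
x_i(t+1)=\max_{1\le j\le N}\,[x_j(t)+s_{i,j}(t)],
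\label{model}
\end{equation}
where the $s_{i,j}(t)$ are independent with density $\rho$. We write $c,C$ for
positive constants and $s_+=\max(s,0)$. We say that $\rho$ has an
\emph{exponential tail} if, for some $0<\kappa\le\frac12$,
\begin{equation}
|e^s\rho(s)-1|\le C(1+s_+)^{-1-\kappa}\quad\text{for all }s,\qquad
\rho(s)\le Ce^{cs}\quad\text{for }s<0.
\label{tail}
\end{equation}
Up to an affine change of $s$, this covers the Gumbel, exponential, logistic and
Laplace distributions. The \emph{Gaussian} case is
$\rho(s)=g(s)\equiv e^{-s^2/2}/\sqrt{2\pi}$. We shall use a rate $r$, a width
$W=\ln(N/r)$, a small parameter $\epsilon$, a scale $\gamma$ and a reference
velocity $v_0$:
\begin{equation}
\begin{array}{llll}
\text{exponential tail:}\quad& r=1/L,&\epsilon=L^{-\kappa},&\gamma=1,\quad v_0=L+\ln W,\\[2pt]
\text{Gaussian:}& r=2\pi^2/L^2,\quad&\epsilon=L^{-1/2},\quad&\gamma=v_0\simeq\sqrt{2L}\ \text{ fixed by (\ref{gammadef})}.
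\end{array}
\label{param}
\end{equation}
From now on $x_i(t)$ stands for $\gamma[x_i(t)-v_0t]$. The steps become
$S=\gamma(s-v_0)$, and we call $p$ their density.

Throughout, $N$ is large. We write $a\lesssim b$, or $a=\Ot(b)$, when
$|a|\le C(\ln L)^Cb$ with $C$ independent of $N$, of time and of the
configuration. A quantity is \emph{negligible} if it is smaller than every power
of $1/L$. We set $B=\ln^2L$, so that $e^{-cB}$ is negligible.

To locate the front we use a continuous weight $\phi$ such that
\begin{equation}
\phi=1\ \text{ outside }(0,W),\qquad c\le\phi\le L,\qquad|\phi'|\le C\epsilon\phi .
\label{phi}
\end{equation}
For an exponential tail $\phi\equiv1$. In the Gaussian case $\phi$ is an
eigenfunction constructed below. The position $X$ of a configuration is the
unique solution of
\begin{equation}
\sum_je^{x_j-X-W}\phi(x_j-X)=1.
\label{Xdef}
\end{equation}
For $\phi\equiv1$ this is the definition of \cite{BD04}, up to a constant. We
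call a configuration \emph{centered} if $X=0$. Every term of (\ref{Xdef}) is at
most $1$ and one of them is at least $1/N$, so a centered configuration has
$0\le\max_jx_j\le W$. Moreover, the width of the cloud never exceeds the range
of the $N^2$ steps last used. Hence $X_t$, the rightmost particle and the center
of mass all have the same velocity and diffusion constant. In the original units
these are
\[
v_N=v_0+\lim_{t\to\infty}\frac{\langle X_t\rangle}{\gamma t},\qquad
D_N=\lim_{t\to\infty}\frac{\var X_t}{\gamma^2t}.
\]
The limits exist because the cloud regenerates \cite{CQR}. Our estimates apply
in any case to the upper and lower limits.

We shall prove that in both cases, uniformly in $t\ge0$, in the initial
configuration and in $\delta$ in any compact subset of $(-1,\infty)$,
\begin{equation}
\ln\big\langle e^{-\delta(X_t-X_0)}\big\rangle=rt\,\Psi(\delta)+\Ot\big((1+rt)\epsilon\big),
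\qquad
\Psi(\delta)=\delta\left[\frac{\Gamma'(1+\delta)}{\Gamma(1+\delta)}+2\gamma_E-1\right],
\label{main}
\end{equation}
where $\gamma_E$ is Euler's constant, and that
\begin{equation}
v_N=v_0+\frac r\gamma\,[1-\gamma_E+o(1)],\qquad
D_N=\frac r{\gamma^2}\left[\frac{\pi^2}3+o(1)\right].
\label{vD}
\end{equation}
We first reduce these statements to two bounds on the shape of the front. We
then prove the bounds for each kind of disorder, which leads to the explicit
results (\ref{resE}) and (\ref{resG}).

\medbreak

Consider one time step from a centered configuration $x$, and define
\[
f(y)=e^y\sum_jp(y-x_j),\qquad P_j(y)=\prob(S>y-x_j),\qquad
\Lambda(y)=\sum_jP_j(y)=\int_y^\infty e^{-z}f(z)\,dz .
\]
The new positions $y_1,\dots,y_N$ are independent. Their distribution function
is $F=\prod_j(1-P_j)$ and their density is $e^{-y}\nu(y)$, where
$\nu(y)=e^y\sum_jp(y-x_j)\prod_{k\ne j}[1-P_k(y)]$. One has
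\begin{equation}
f(1-\Lambda)\le\nu\le f,\qquad
|\nu-fe^{-\Lambda}|\le Cf\,(1+\Lambda)e^{-\Lambda}\max_jP_j .
\label{nu}
\end{equation}
The second bound follows from
$F\le\prod_{k\ne j}(1-P_k)\le e^{P_j-\Lambda}$ and from
$e^{-\Lambda}-F\le e^{1-\Lambda}\sum_kP_k^2$, which is obtained by replacing the
factors of $F$ by $e^{-P_k}$ one at a time.

In a typical configuration $f$ is close to $\phi$. We measure the departure from
this shape by the smallest number $\eta=\eta(x)\ge\epsilon$ such that
\begin{subequations}\label{eta}
\begin{align}
&|f-\phi|\le\eta\phi\ \text{ on }[-B,W+B],\qquad f\le1+\eta\ \text{ on }[W+B,\infty),\label{etaa}\\
&\Big|\,r\int_0^Wf\phi\,dy-1\Big|\le r\eta,\label{etab}\\
&P_j(y)\le\eta e^{-y}\quad\text{for all $j$ and all }|y|\le B.\label{etac}
\end{align}
\end{subequations}
Let $\eta_t$ be its value for the centered configuration at time $t$, and let
$T=\lceil1/r\rceil$. The two bounds we need are that, for every initial
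configuration,
\begin{align}
r\eta&\lesssim\epsilon,\label{H1}\\
\sum_{t<T}\langle\eta_t\rangle&\lesssim\epsilon/r.\label{H2}
\end{align}
For the moment we assume only (\ref{H1}). It implies $1+\eta\le L^2$.

By (\ref{phi}) and (\ref{etaa}), $\Lambda(y)\le C(1+\eta)\phi(y)e^{-y}$ for
$y\ge-B$. Since $e^{-y}\nu$ is a probability density,
$\int_{-\infty}^y\nu\le e^y$ for every $y$. With (\ref{nu}) this gives
\begin{equation}
\int_{-\infty}^W|\nu-f\one_{y>0}|\,\phi\,dy\le1+\int_0^Wf\phi\min(1,\Lambda)\,dy\lesssim1+\eta,
\label{bias}
\end{equation}
and the contribution of $|y|>B$ to the left side is negligible.

Our first task is to bound the noise. Call a function $\psi$ \emph{admissible}
if $|\psi|\le\phi$ and $|\psi'|\le\phi$ on the whole line. Let $\sigma$ be the
measure with a mass $e^{y_i-W}$ at each $y_i$. Its average is $r\nu(y)dy$. We
claim that, for any fixed $0<q<1$,
\begin{equation}
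\Delta\equiv\sup_{\psi\ \rm admissible}\Big|\int\psi\,d\sigma-r\int_0^W\psi f\,dy\Big|
\qquad\text{satisfies}\qquad
\big\langle\min(\Delta,\Delta^q)\big\rangle\lesssim r(1+\eta).
\label{noise}
\end{equation}
As $\min(\Delta,\Delta^q)$ is subadditive in $\Delta$, three regions can be
treated separately. The region $y>W$ contributes at most $\sigma(W,\infty)$, and
\[
\langle\sigma(W,\infty)^q\rangle\le r\int_W^\infty e^{(q-1)(y-W)}\nu\,dy\le Cr(1+\eta).
\]
The region $L<y\le W$ has length $O(\ln L)$, so its mean contribution is at most
$2r\int_L^Wf\phi\lesssim r(1+\eta)$. In the region $y\le L$, replacing $\sigma$
by its average leaves $r$ times (\ref{bias}) at most. There remains the centered
measure $\bar\sigma=\sigma-\langle\sigma\rangle$. An integration by parts bounds
its contribution, for all admissible $\psi$ at once, by
$\phi(L)|\bar\sigma(-\infty,L]|+\int_{-\infty}^L\phi(y)|\bar\sigma(-\infty,y]|\,dy$.
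The $y_i$ being independent,
\[
\big\langle\bar\sigma(-\infty,y]^2\big\rangle\le r^2\int_{-\infty}^ye^{z-L}\nu(z)\,dz
\le Cr^2(1+\eta)\phi(y)e^{y-L}.
\]
Since $\phi(y)\le Ce^{C\epsilon(L-y)}$ for $y\le L$, this last contribution has
mean at most $Cr\sqrt{1+\eta}$. This proves (\ref{noise}).

Let $X'$ be the new position of the front, and set
\[
A=\int\phi\,d\sigma=\sum_ia(y_i),\qquad a(y)=e^{y-W}\phi(y).
\]
The logarithmic derivative of $a$ is $1+O(\epsilon)$. Therefore (\ref{Xdef}) and
(\ref{etab}) give
\begin{equation}
X'=[1+O(\epsilon)]\ln A,\qquad|A-1|\le\Delta+r\eta .
\label{XA}
\end{equation}
For a centered configuration we write $m(\psi)=\sum_je^{x_j-W}\psi(x_j)$, so
that $m(\phi)=1$. After one step and recentering, this sum becomes
$m'(\psi)=\int e^{-X'}\psi(y-X')\,d\sigma(y)$. If $\psi$ is admissible and
$\Delta\le\frac14$, it differs from $\int\psi\,d\sigma$ by at most
$C|X'|\le C(\Delta+r\eta)$. In all cases $|m'(\psi)|\le1$. So for all admissible
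$\psi$,
\begin{equation}
\Big|m'(\psi)-r\int_0^W\psi f\,dy\Big|\le\Xi\equiv C[\min(\Delta,1)+r\eta],
\qquad\langle\Xi\rangle\lesssim r(1+\eta).
\label{step}
\end{equation}

We now compute the distribution of $X'$. Since $A$ is a sum of independent
terms,
\[
\langle e^{-uA}\rangle=\Big[1-\frac{J(u)}N\Big]^N,\qquad
J(u)=r\int\nu\phi\,\frac{1-e^{-ua}}a\,dy=u\,r\int_0^Wf\phi\,dy+ruI_1+rI_2,
\]
where
\[
I_1=\int_{-\infty}^W(\nu-f\one_{y>0})\phi\,dy,\qquad
I_2=\int\nu\phi\left[\frac{1-e^{-ua}}a-u\one_{y<W}\right]dy .
\]
The integral $I_1$ comes from the bulk of the front. Suppose that
$\eta\le\frac12$. For $|y|\le B$, (\ref{etaa}) shows that $f$, $\phi$ and
$e^y\Lambda$ are $1+\Ot(\eta)$ and lie between two positive constants. Then
$\max_jP_j\le C\eta\Lambda$ by (\ref{etac}), and (\ref{nu}) yields
$\nu=\exp(-e^{-y})+\Ot(\eta)$. Consequently
\[
I_1=\int\big[\exp(-e^{-y})-\one_{y>0}\big]dy+\Ot(\eta)=-\gamma_E+\Ot(\eta).
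\]
For $\eta>\frac12$ the same estimate is a consequence of (\ref{bias}).

The integral $I_2$ comes from the tip. Take $0<u\le L^2$. The bracket in $I_2$
is bounded by $u\min(1,ua)$ for $y<W$ and by $\min(u,1/a)\le u^qa^{q-1}$ for
$y>W$. The region $|y-W|>B$ thus contributes a negligible multiple of $u+u^q$.
For $|y-W|\le B$ we have $\nu\phi=1+\Ot(\eta)$, and replacing $a$ by $e^{y-W}$
changes the bracket by $\Ot(\epsilon u)$. Hence, up to $\Ot(\eta(u+u^q))$,
\[
I_2=\int_0^\infty\big(1-e^{-ua}-ua\one_{a<1}\big)\frac{da}{a^2}=u(1-\gamma_E-\ln u).
\]
Together with (\ref{etab}), these two evaluations give
\[
J(u)=u+ru(1-2\gamma_E-\ln u)+\Ot\big(r\eta(u+u^q)\big).
\]
In particular $J-u\lesssim\epsilon(u+u^q)$. Also
$(J-u)^2\lesssim r\eta(u+u^q)^2$, because $r\le\epsilon\le\eta$ and
$r\eta\lesssim\epsilon$. Expanding the exponential, we obtain for $0<u\le L^2$
\begin{equation}
\langle e^{-uA}\rangle-e^{-u}=r\,ue^{-u}(\ln u+2\gamma_E-1)+\Ot\big(r\eta\,u^qe^{-u/3}\big).
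\label{laplace}
\end{equation}

Small values of $A$ play no role. Indeed $J(L^2)\ge L^2/2$, so that
$\langle e^{-uA}\rangle\le e^{-L^2/2}$ for $u\ge L^2$ and
$\prob(A<\frac14)\le e^{-L^2/4}$. Furthermore $A\ge c\,e^{\max_iy_i-W}$, and
since $\max_jx_j\ge0$, $\max_iy_i$ is at least the maximum of $N$ independent
copies of $S$. The left tail of $\rho$ then gives
$\langle A^{-n}\rangle\le e^{C_nL}$ for each fixed $n$. It follows that
$\langle e^{-uA}\rangle\le Cu^{-n}e^{C_nL}$, and the geometric mean of our two
bounds is $Cu^{-n/2}e^{-L^2/4+C_nL/2}$. So the range $u>L^2$ is negligible in
the identity
\[
\langle A^{-\delta}\rangle-1=\frac1{\Gamma(\delta)}\int_0^\infty
u^{\delta-1}\big(\langle e^{-uA}\rangle-e^{-u}\big)\,du,\qquad\delta>-1 .
\]
Inserting (\ref{laplace}) with $q>-\delta$ gives
$\langle A^{-\delta}\rangle=1+r\Psi(\delta)+\Ot(r\eta)$.

To return to $X'$, note that for $A\ge\frac14$, (\ref{XA}) implies
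$|e^{-\delta X'}-A^{-\delta}|\le C\epsilon\min(|A-1|,|A-1|^q)$. By
(\ref{noise}), the mean of this quantity is $\Ot(r\eta)$. The event $A<\frac14$
contributes a negligible amount, by the Cauchy-Schwarz inequality. We conclude
that, locally uniformly in $\delta>-1$,
\begin{equation}
\Psi_x(\delta)\equiv\ln\langle e^{-\delta X'}\rangle=r\Psi(\delta)+\Ot\big(r\eta(x)\big).
\label{onestep}
\end{equation}

The successive displacements are correlated through the shape of the front, and
this is where (\ref{H2}) enters. Take $X_0=0$, and let
$V_t=C(\ln L)^Cr\eta_t$ bound the error in (\ref{onestep}) at time $t$. By
(\ref{H2}), $\langle\sum_{t<T}V_t\rangle\le\alpha$ for every initial
configuration, with some $\alpha\lesssim\epsilon$. In particular
$V_t\le\alpha$. We use Khas'minskii's argument \cite{Khas} with
$n=1/(4\alpha)$. Expanding the product and applying the Markov property to each
ordered sequence of times, we get
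\[
\Big\langle e^{n\sum_{t<T}V_t}\Big\rangle\le\Big\langle\prod_{t<T}(1+2nV_t)\Big\rangle
\le\sum_{k\ge0}(2n\alpha)^k=2 .
\]
On the other hand, $\exp[-\delta X_t-\sum_{t'<t}\Psi_{x(t')}(\delta)]$ is a
martingale of mean $1$. Let $\theta=n/(n-1)$. H\"older's inequality, applied
with the martingales of parameters $\theta\delta$ and $\delta/\theta$, shows
that for $t\le T$
\[
\theta\,[rt\Psi(\delta/\theta)-4\alpha\ln2]\le\ln\langle e^{-\delta X_t}\rangle
\le rt\Psi(\theta\delta)/\theta+4\alpha\ln2 .
\]
As $\theta=1+O(\alpha)$, this is (\ref{main}) for $t\le T$. The estimate holds
for every initial configuration, so it can be iterated, and (\ref{main}) follows
for all $t$.

Several consequences can be read from the expansion
$\Psi(\delta)=(\gamma_E-1)\delta+\sum_{n\ge2}\zeta(n)(-\delta)^n$. Jensen's
inequality, applied to (\ref{main}) with small $\delta$ of both signs, gives the
velocity in (\ref{vD}). Convergence of generating functions near $\delta=0$
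implies convergence of moments. Hence, uniformly in the initial configuration
and for $rt$ bounded,
\begin{equation}
\langle X_t-X_0\rangle=rt(1-\gamma_E)+o(1),\qquad
n\text{-th cumulant of }X_t=rt\,n!\,\zeta(n)+o(1)\quad(n\ge2).
\label{cumul}
\end{equation}
Finally, by the Markov property, the finite dimensional distributions of
$X_{\lfloor\tau/r\rfloor}-X_0$ converge to those of the L\'evy process with
Laplace exponent $\Psi$. Up to a drift and a change of time unit, this is the
process found in \cite{Maillard}.

\medbreak

The diffusion constant requires a separate argument, since one cannot
differentiate the error term in (\ref{main}) and since weak correlations could
accumulate over times much longer than $T$. We show that the mean future
position depends on the present configuration only through $X$, up to $o(1)$.

Let $M_n=\max_ix_i(n)$, and let $H_n(x)$ be its mean when $x(0)=x$. The function
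$H_n$ is nondecreasing in each $x_j$ and commutes with translations. Define
\[
\omega_n=\sup_x\,[H_n(x)-X(x)]-\inf_x\,[H_n(x)-X(x)] .
\]
At fixed $N$ the sequence $\omega_n$ is bounded. Indeed $H_n(x)-\max_jx_j$ lies
between the values of $H_n$ at $(0,-\infty,\dots,-\infty)$ and at $(0,\dots,0)$,
and these differ by at most the mean range of $N^2$ steps. We claim that
\begin{equation}
\limsup_{n\to\infty}\omega_n=o(1)\qquad\text{as }N\to\infty .
\label{forget}
\end{equation}

We first check that the last particles hardly matter. For $n\ge1$ one has
$M_n=\max_j(x_j+Y_j)$, where the best path weights $Y_j$ are exchangeable and do
not depend on $x$. Exchanging $Y_j$ and $Y_k$ shows that if $x_j\le x_k$, then
$j$ is no more likely than $k$ to realize the maximum. A leftmost particle
therefore realizes it with probability at most $1/N$. Let $\hat x_j=\max(x_j,-b)$.
Evaluating $x_j+Y_j$ at the index which is optimal for $\hat x$, we find
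\begin{equation}
H_n(\hat x)\le H_n(x)+\frac1N\sum_j(-b-x_j)_+ .
\label{low}
\end{equation}

Call a centered configuration \emph{good} if $\eta\le\sqrt\epsilon$, and take
$b=\frac14\ln(1/\epsilon)$. For a good configuration, (\ref{etac}) and
monotonicity give $P_j(z)\le\epsilon^{1/4}$ for $z\ge-b$. Then (\ref{etaa})
gives
\[
-\ln F(z)=e^{-z}\phi(z)\,[1+O(\epsilon^{1/4})]\qquad\text{for }-b\le z\le W+1 .
\]
If $x$ and $\tilde x$ are both good, it follows that
$F(z+C\epsilon^{1/4})\ge\tilde F(z)$ on $[-b,W]$. Generate their successors $y$
and $\tilde y$ by applying $F^{-1}$ and $\tilde F^{-1}$ to the same $N$ uniform
variables. Then
\[
y_i\le\max(\tilde y_i,-b)+C\epsilon^{1/4}\quad\text{for all }i,
\]
unless some $\tilde y_i$ exceeds $W$. This exceptional event has probability at
most $N\tilde\Lambda(W)\le Cr$. When it occurs we use
$H_n(y)-H_n(\tilde y)\le\omega_n+X(y)-X(\tilde y)$, where $X(y)$ and
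$X(\tilde y)$ have bounded second moments by (\ref{onestep}). Otherwise we use
(\ref{low}), whose last term has the negligible mean
\[
\int_{-\infty}^{-b}\tilde F(z)\,dz\le3L\,\tilde F(-b)+\int_{-\infty}^{-3L}\prob(S\le z)\,dz .
\]
Averaging, and exchanging the roles of $x$ and $\tilde x$, we obtain
\begin{equation}
|H_{n+1}(x)-H_{n+1}(\tilde x)|\le C\epsilon^{1/4}+C\sqrt r+Cr\,\omega_n
\qquad\text{for good }x,\tilde x .
\label{good}
\end{equation}

Now let $x$ be any centered configuration and let $n>T+1$. By the Markov
property,
\[
H_n(x)=\frac1T\sum_{t<T}\big\langle H_{n-t}(x(t))\big\rangle .
\]
By (\ref{H2}), the mean fraction of times $t<T$ at which the centered
configuration is not good is $\Ot(\sqrt\epsilon)$. Fix a good configuration
$x^\circ$. The difference $H_{n-t}(x(t))-X_t-H_{n-t}(x^\circ)$ is bounded by
(\ref{good}) at good times, and by $\omega_{n-t}$ at the other times. By
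(\ref{cumul}), $\langle X_t\rangle$ does not depend on $x$, up to $o(1)$.
Therefore
\[
\omega_n\le o(1)\Big[1+\max_{n-T\le n'\le n}\omega_{n'}\Big],
\]
where $o(1)$ is uniform in $n$. Since $\omega_n$ is bounded, taking the upper
limit proves (\ref{forget}).

To conclude, write $M_n-\langle M_n\rangle$ as the sum of the orthogonal
increments of the martingale $H_{n-kT}(x(kT))$, $k=0,1,\dots$, with a last
shorter block if needed. The $k$-th increment differs by at most
$\omega_{n-kT}$ from $X_{kT}-\langle X_{kT}\,|\,x((k-1)T)\rangle$. By
(\ref{cumul}), the latter variable has variance $\pi^2/3+o(1)$. By
(\ref{forget}), $\omega_{n-kT}=o(1)$ except for a number of blocks which does
not grow with $n$. Thus $\var M_n/n$ tends to $r[\pi^2/3+o(1)]$, which completes
the derivation of (\ref{vD}) from (\ref{H1}) and (\ref{H2}).

\medbreak

For an exponential tail, these two bounds are easy to obtain. Set
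$h(s)=e^s\rho(s)$ and $w_j=e^{x_j-W}$, so that $\sum_jw_j=1$. With the values
(\ref{param}),
\[
f(y)=\frac LW\sum_jw_j\,h(y+v_0-x_j),\qquad P_j(y)\le Cw_je^{-y},\qquad v_0\ge W .
\]
The function $\chi(x)=[1+(W-x)_+]^{-\kappa}$ is admissible, and (\ref{tail})
gives
\[
f(y)-1\lesssim\epsilon+m(\chi)\quad\text{for }y\ge-B,\qquad
\Big|r\int_0^Wf\,dy-1\Big|\le Cr\,m(\chi).
\]
For each $j$, either $w_j\le1/L$ or $\chi(x_j)\ge1/(1+\ln L)$, so that
$w_j\lesssim\epsilon+m(\chi)$. The three conditions (\ref{eta}) therefore hold
with $\eta\lesssim\epsilon+m(\chi)\lesssim1$, which proves (\ref{H1}). As
$f\le C$, (\ref{step}) gives
$\langle m'(\chi)\rangle\le Cr\int_0^W\chi\,dy+\Ot(r)\lesssim\epsilon$. Hence
$\langle\eta_t\rangle\lesssim\epsilon$ for all $t\ge1$, which proves
(\ref{H2}). For every distribution satisfying (\ref{tail}), we thus have
\begin{equation}
v_N=L+\ln L+\frac{\ln L}L+\frac{1-\gamma_E}L+o\Big(\frac1L\Big),\qquad
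D_N=\frac{\pi^2}{3L}+o\Big(\frac1L\Big).
\label{resE}
\end{equation}
These formulas, and the limit $t\to\infty$ of (\ref{main}), are those found in
\cite{BD04} for the Gumbel distribution.

\medbreak

In the Gaussian case the front remembers its shape for about $L$ steps, and we
need to understand the linear evolution. Let $\mathcal G$ be the operator with
kernel $g(x-y)$ on the interval $[0,\ell]$, for large $\ell$. It is symmetric
and nonnegative. We denote by $\lambda(\ell)>\lambda_2$ its two largest
eigenvalues and by $g_n(x,y)$ the kernel of $\mathcal G^n$. We also set
$d(x)=\min(x,\ell-x)$.

We use two classical facts about the random walk with steps of density $g$,
started from $x\ge0$ and stopped when it first becomes negative. First, it
survives $n$ steps with probability at most $C(1+x)/\sqrt n$ \cite{Kozlov}.
Second, let $U(x)$ be $x$ plus the mean overshoot below $0$. Then
\begin{equation}
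U(x)=\int_0^\infty g(x-y)U(y)\,dy,\qquad U(0)=\frac1{\sqrt2},\qquad
\hat U(x)\equiv U(x)-x-\beta=O(e^{-cx}),
\label{U}
\end{equation}
with $\beta=-\zeta(\frac12)/\sqrt{2\pi}$. The constants can be found in
\cite{Siegmund,CP}, and the exponential rate is Stone's renewal theorem
\cite{Stone} applied to the ladder heights. Cut a path of $n$ steps into three
pieces. Applying the first fact to the two outer pieces, and bounding the
density of the middle one by $C/\sqrt n$, we get
\begin{equation}
g_n(x,y)\le C\,[1+d(x)]\,[1+d(y)]\,n^{-3/2}.
\label{ballot}
\end{equation}

With $k=\pi/(\ell+2\beta)$ and $\lambda_0=e^{-k^2/2}$, consider the trial
function
\[
\Phi_0(x)=\sin[k(x+\beta)]+k\hat U(x)+k\hat U(\ell-x).
\]
It is symmetric about $\ell/2$ and lies between two positive multiples of
$k[1+d(x)]$. In $L^2(0,\ell)$, $\|\Phi_0\|^2=\ell/2+O(1)$. Convolution with $g$
on the whole line multiplies the sine by $\lambda_0$. Restricting the
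integration to $[0,\ell]$ removes the term
\[
\int_{-\infty}^0g(x-y)\sin[k(y+\beta)]\,dy=k\int_{-\infty}^0g(x-y)(y+\beta)\,dy+O(k^3e^{-x})
\]
and its mirror image. On the other hand, (\ref{U}) gives
\[
\mathcal G\hat U(x)=\hat U(x)+\int_{-\infty}^0g(x-y)(y+\beta)\,dy+O(e^{-c\ell}).
\]
The boundary terms cancel, and we are left with
\begin{equation}
R\equiv(\mathcal G-\lambda_0)\Phi_0=O\big(k^3e^{-c\,d(x)}\big).
\label{resid}
\end{equation}

To bound $\lambda_2$, compare $g(x-y)$ with the time one kernel of Brownian
motion killed outside $[-\ln\ell,\ell+\ln\ell]$. By the reflection principle
they differ by at most $2g(2\ln\ell)$ on $[0,\ell]^2$. The min-max principle
then gives $\lambda_2\le\exp[-2\pi^2/(\ell+2\ln\ell)^2]+o(\ell^{-2})$, so that
$\lambda_0-\lambda_2\ge c/\ell^2$.

Decompose $\Phi_0=\Phi+\Phi_1$, where $\Phi$ is the projection of $\Phi_0$ on
the leading eigenfunction. The gap implies
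$\|\Phi_1\|\le C\ell^2\|R\|\le C/\ell$. Hence
$(\lambda-\lambda_0)\|\Phi\|^2=\int(\Phi_0-\Phi_1)R=O(\ell^{-4})$, that is,
$\lambda=\lambda_0+O(\ell^{-5})$. For a pointwise bound we iterate the equation
$\lambda\Phi_1=\mathcal G\Phi_1-R+(\lambda-\lambda_0)\Phi_0$ a number
$n=\lceil\ell^2\rceil$ of times. As $\lambda^{-n}\le C$, (\ref{ballot}) and
(\ref{resid}) give
\[
|\Phi_1(x)|\le Cg_{2n}(x,x)^{1/2}\|\Phi_1\|+C\sum_{j<n}\mathcal G^j|R|(x)+Cn\ell^{-5}
\le C[1+d(x)]\,\ell^{-5/2}.
\]
In summary,
\begin{equation}
\ln\lambda(\ell)=-\frac{\pi^2}{2(\ell+2\beta)^2}+O(\ell^{-5}),\qquad
\frac{\lambda_2}\lambda\le1-\frac c{\ell^2},\qquad
\Phi=\Phi_0\,[1+O(\ell^{-3/2})].
\label{spec}
\end{equation}

We can now fix $\gamma=v_0$ as a solution of
\begin{equation}
Ne^{-\gamma^2/2}\,\lambda(W/\gamma)=1 .
\label{gammadef}
\end{equation}
By continuity there is one with $2L-1<\gamma^2<2L$. Set
$\ell=W/\gamma\simeq\sqrt{L/2}$. We define $\phi(x)=\Phi(x/\gamma)/\Phi(0)$ on
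$[0,W]$ and $\phi=1$ elsewhere. On $[0,W]$, $\phi$ lies between two positive
multiples of $1+d(x/\gamma)$. Since $\Phi(0)=[1+O(1/\ell)]\,k/\sqrt2$,
\begin{equation}
\int_0^W\phi^2\,dx=\frac{\gamma\ell^3}{\pi^2}[1+O(1/\ell)]=\frac{1+O(\epsilon)}r .
\label{norm}
\end{equation}
This relation is the reason for our choice of $r$.

The step $S$ is Gaussian with mean $-\gamma^2$ and variance $\gamma^2$. By
(\ref{gammadef}), $K(y)\equiv Ne^yp(y)=g(y/\gamma)/(\gamma\lambda)$. For any
real $x$, define $\mathcal K\psi(x)=\int_0^WK(z-x)\psi(z)\,dz$. Then
\begin{equation}
rf(y)=m\big(K(y-\cdot)\big),\qquad r\int_0^W\psi f\,dy=m(\mathcal K\psi),\qquad
\mathcal K\phi=\phi\ \text{ on }[0,W].
\label{lin}
\end{equation}
Because $\phi(z)\le C\phi(x)+C|z-x|/\gamma$, we also have
\begin{equation}
|\psi|\le\phi\ \text{ on }[0,W]\quad\Longrightarrow\quad
|\mathcal K\psi|\le C\phi\ \text{ and }\ |(\mathcal K\psi)'|\le C\epsilon\phi\ \text{ on the whole line}.
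\label{smooth}
\end{equation}
The choice $\psi=\phi$ completes the verification of (\ref{phi}).

Let us bound $\eta$ in terms of $\eta^*=\sup_{[0,W]}|f/\phi-1|$. Condition
(\ref{etac}) holds with $\eta=\epsilon$, since
$\prob(S>-B-W)\le N^{-1/5}$. In (\ref{etab}), the left side is
$|m(\mathcal K\phi-\phi)|$, and only the particles with $x_j<0$ contribute to
it. By (\ref{smooth}), it is at most
$Ne^{-W}\sup_{x<0}C\epsilon|x|e^x\le Cr\epsilon$. It remains to check
(\ref{etaa}) outside $[0,W]$. Distinguishing $|z|\le\gamma\ln L$ from
$|z|>\gamma\ln L$ in $K'(z)=-zK(z)/\gamma^2$, we see that
$|f'|\le C\epsilon f\ln L$ up to a negligible term. So $f$ changes by
$\Ot(\epsilon(1+\eta^*))$ within a distance $B$ of either endpoint. Moreover $f$
decreases beyond $W$, because all $x_j\le W$. Altogether
$\eta\lesssim\epsilon+\eta^*$. Since $rf\le C\sup K\le C\epsilon$, this proves
(\ref{H1}).

To prove (\ref{H2}), fix $y\in[0,W]$ and define $K_1(x)=K(y-x)$ and
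$K_{j+1}=\mathcal KK_j$. For $x\in[0,W]$ we have
$K_j(x)=g_j(x/\gamma,y/\gamma)/(\gamma\lambda^j)$. When $j\le\ell^2$, this is at
most $C\epsilon j^{-3/2}\phi(x)\phi(y)$ by (\ref{ballot}). For larger $j$ we use
the fact that $\sup_{[0,W]}K_j/\phi$ does not increase with $j$, together with
$\epsilon\ell^{-3}\le Cr$. By (\ref{smooth}), it follows that
\[
\frac{K_j}{Q_j\,\phi(y)}\ \text{ is admissible},\qquad Q_j=C(\epsilon j^{-3/2}+r).
\]
Let $m_t$, $f_t$ refer to the centered configuration at time $t$, and let
$\Xi_t$ be the error in (\ref{step}) for the step from $t-1$ to $t$. Iterating
(\ref{step}) and (\ref{lin}), we obtain for any $n\le t$
\begin{equation}
\big|rf_t(y)-m_{t-n}(K_{n+1})\big|\le\phi(y)\sum_{j=1}^nQ_j\,\Xi_{t-j+1}.
\label{duhamel}
\end{equation}

Take $n_0=\lceil\ell^2B\rceil$. Then $n_0\lesssim L$ and
$Q\equiv\sum_{j\le n_0}Q_j\lesssim\epsilon$. By the gap in (\ref{spec}),
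$K_{n_0+1}(x)$ equals $\phi(x)\phi(y)/\int_0^W\phi^2$ on $[0,W]$, up to a
negligible term. The particles with $x_j<0$ have a total weight at most $r$ in
$m$, and $Q_{n_0+1}\le Cr$. With (\ref{norm}) we conclude that, for \emph{every}
centered configuration,
\[
m(K_{n_0+1})=r\phi(y)\,[1+O(\epsilon)].
\]
We apply (\ref{duhamel}) with $n=n_0$ when $t\ge n_0$. When $t<n_0$ we apply it
with $n=t$ and use $m_0(K_{t+1})\le Q_{t+1}\phi(y)$. Take the supremum over $y$,
average using $\langle\Xi_t\rangle\lesssim r\langle1+\eta_{t-1}\rangle$, and sum
over $t$. The result is
\[
\sum_{t<T}\langle\eta_t\rangle\lesssim\epsilon T+n_0+\frac Qr+Q\sum_{t<T}\langle1+\eta_t\rangle .
\]
The sum is finite by (\ref{H1}), and $Q\lesssim\epsilon$, so its occurrence on
the right can be absorbed in the left side. As $n_0\lesssim\epsilon/r$, this is
(\ref{H2}).

Equations (\ref{main}) and (\ref{vD}) are now proved for Gaussian disorder. From
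(\ref{spec}) and (\ref{gammadef}),
\[
\gamma=\sqrt{2L}\left[1-\frac{\pi^2}{2(W+2\beta\sqrt{2L})^2}+O(L^{-7/2})\right].
\]
Adding $(1-\gamma_E)r/\gamma$ amounts, at this order, to adding $1-\gamma_E$ to
$W$. Therefore
\begin{equation}
\begin{gathered}
v_N=\sqrt{2L}\left[1-\frac{\pi^2}{2L_{\rm eff}^2}+o\Big(\frac1{L^3}\Big)\right],\qquad
D_N=\frac{\pi^4}{3L^3}+o\Big(\frac1{L^3}\Big),\\
L_{\rm eff}=L-2\zeta(\tfrac12)\sqrt{\frac L\pi}+2\ln L-\ln(2\pi^2)+1-\gamma_E .
\end{gathered}
\label{resG}
\end{equation}

These expressions allow a direct test of the heuristic theories. For Gaussian
disorder the mean field dispersion relation is $v(\gamma)=L/\gamma+\gamma/2$, so
that $\gamma_0=v(\gamma_0)=\sqrt{2L}$ and $v''(\gamma_0)=1/\gamma_0$. The cutoff
shift $-\pi^2\gamma_0^2v''(\gamma_0)/(2L^2)$ is then exactly the leading
correction in (\ref{resG}), although it fails for the Gumbel distribution
\cite{BD04}. The diffusion constant agrees with (\ref{pheno}), amplitude
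included. Our rate $r$ equals the rate $\pi^2\gamma_0^3v''(\gamma_0)/L^3$ of
\cite{BDMM}, so the cumulants (\ref{cumul}) also have the predicted values.

The effective width, however, differs from $L+3\ln L$ in two ways, both due to
the dependence of $v(\gamma)$ on $N$. The logarithmic term is $\ln(1/r)$, which
is $2\ln L$ here, up to a constant. In addition, each end of the front is moved
outward by the mean overshoot $\beta\gamma$ of a single step. This length would
be a constant for an ordinary front, but here it produces the term in $\sqrt L$.

\medbreak

In this work, we have determined the velocity, the diffusion constant and the
scaling limit of the infinite range directed polymer for the exponential tails
(\ref{tail}) and for Gaussian disorder. The same function $\Psi$ describes both
cases, for every initial condition. The disorder enters only through $v_0$,
$\gamma$ and $r$, which are fixed by a linear problem. Solubility is replaced by
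a separation of scales: a single step is much wider than the regions where
saturation and noise act, so that these two effects can be treated as
perturbations of the linear evolution.

Some questions remain open. The cumulants of order $n\ge3$ are established in
(\ref{cumul}) only for times of order $1/r$. When $t\to\infty$ first, we control
their generating function (\ref{main}) for real $\delta$, but not its
derivatives beyond the second. We expect the method to extend to tails
$\exp(-s^\alpha)$ with $\alpha>1$, but this requires the analogue of
(\ref{spec}) for a kernel which is not symmetric, and we have not proved it.
Lastly, the separation of scales is absent in the noisy F-KPP equation itself,
for which our results do not settle (\ref{pheno}).

\end{document}
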